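\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Ts}{Ts}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Tseitin formulas and tree-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy

\begin{abstract}
Let $G$ be a connected graph of bounded degree and tree-width $k$. We
prove that every resolution refutation of a Tseitin formula on $G$ has
size $2^{\Omega(k/\sqrt{\log k})}$, however many vertices $G$ has. This
is optimal up to the factor $\sqrt{\log k}$, and shows that the correct
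power of $k$ in the exponent is $1$. Such a bound was known for regular
resolution, while for unrestricted resolution the excluded grid theorem
gave only a small power of $k$. The result extends to graphs of
arbitrary degree, to polynomial calculus and to sums of squares.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a connected graph and let $b\colon V(G)\to\F_2$ be a function
whose values sum to $1$. The \emph{Tseitin formula} $\Ts(G,b)$ has a
Boolean variable $x_e$ for each edge $e$, and requires that
$\sum_{e\ni v}x_e=b(v)$ in $\F_2$ for each vertex $v$. The equation at
$v$ is written as $2^{\deg(v)-1}$ clauses, called \emph{axioms}. The sum
of all equations is $0=1$, so the formula is unsatisfiable. A
\emph{resolution refutation} derives the empty clause from the axioms by
the rule that infers $A\vee B$ from $A\vee x$ and $B\vee\neg x$. Its
\emph{size} is its number of clauses. It is \emph{regular} if no variable
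is resolved twice along a path of the derivation.

\smallskip

These formulas gave the first superpolynomial lower bound for regular
resolution~\cite{Tse68}, and they have been a standard test for proof
systems ever since. Unrestricted resolution needs exponential size on
expanders~\cite{Urq87} and on grids~\cite{DR01}. For an arbitrary graph,
the relevant parameter is the tree-width of the line graph $L(G)$, which
is $\Theta(\tw(G))$ when $G$ has bounded degree. Alekhnovich and Razborov
proved the following upper bound.

\begin{theorem}[\cite{AR11}]\label{thm:upper}
If $k=\tw(L(G))$, then $\Ts(G,b)$ has a regular resolution refutation of
size $2^{O(k)}|E(G)|^{O(1)}$, and one can be found in time
$2^{O(k)}|E(G)|^{O(1)}$.
\end{theorem}

Itsykson, Riazanov, Sagunov and Smirnov~\cite{IRSS21} gave an almost
matching lower bound for regular resolution. De Colnet and Mengel made it
tight for bounded degree, and the dependence on the degree in their
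result was later removed in~\cite{IRS22}.

\begin{theorem}[\cite{dCM23}]\label{thm:regular}
If $G$ has maximum degree $\Delta$, then every regular resolution
refutation of $\Ts(G,b)$ has size at least
$2^{\Omega(\tw(G)/\Delta)}/|V(G)|$.
\end{theorem}

The proofs depend on regularity, and they leave the main case open.

\begin{prob}\label{pro:main}
How does the size of unrestricted resolution refutations of $\Ts(G,b)$
depend on tree-width? Is it $2^{\Omega(\tw(G))}$ when $G$ has bounded
degree?
\end{prob}

We know of two general lower bounds. For bounded degree, the size-width
relation of Ben-Sasson and Wigderson~\cite{BW01} gives
$2^{\Omega(k^2/|E(G)|)}$, which says nothing once $G$ has $k^2$ edges.
Alternatively, one can restrict the formula to a large wall, as Galesi,
Itsykson, Riazanov and Sofronova~\cite{GIRS23} do for bounded-depth Frege
systems. This gives $2^{k^{\varepsilon}}$, where $\varepsilon$ is limited
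by the excluded grid theorem: to $1/9$ with~\cite{CT21}, and to $1/6$ with
the recent preprint~\cite{Haj26}. No grid theorem can take $\varepsilon$
beyond $1/2$, as cubic expanders show.

\smallskip

We show that the right power of $k$ is $1$, and we do so for two stronger
proof systems as well. A \emph{term} is a monomial in the variables $x_e$
and $\bar x_e$, where $\bar x_e$ stands for $1-x_e$. We identify a clause
with the term that equals $1$ exactly when the clause is false. A
\emph{polynomial calculus refutation} over a field derives the polynomial
$1$ from the axioms and the polynomials $x_e^2-x_e$ and
$x_e+\bar x_e-1$, by linear combinations and multiplications by
variables. Its size is its total number of monomials. A
\emph{sum-of-squares refutation} is an identity
$-1=\sum_i q_i^2+\sum_j h_jt_j$ that holds for all Boolean assignments,
where the $t_j$ are axioms and the $q_i$ and $h_j$ are non-zero real
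polynomials. Its size is the total number of monomials in the $q_i$ and
$h_j$. Logarithms are binary unless written $\ln$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. Let $G$ be a
connected graph of maximum degree $\Delta$, with $k=\tw(L(G))\ge 2$.
Suppose that $\Ts(G,b)$ has a refutation of size $s$ in resolution, in
polynomial calculus over a field of characteristic other than $2$, or in
the sum-of-squares system. Then
\[
  \log s+\Delta\ \ge\ \frac{c\,k}{\sqrt{\log k}}.
\]
\end{theorem}

The summand $\Delta$ is necessary, since the formula on a star has a
refutation of linear size. It is also harmless, since the formula itself
has at least $2^{\Delta-1}$ clauses. Together with
Theorem~\ref{thm:upper}, we get the following for graphs of any degree.

\begin{corollary}\label{cor:auto}
Let $z\ge 4$ be an upper bound on both the number of clauses of
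$\Ts(G,b)$ and the size of its smallest resolution refutation. Then the
formula has a regular refutation of size $z^{O(\sqrt{\log\log z})}$, and
one can be found in time $z^{O(\sqrt{\log\log z})}$.
\end{corollary}

Indeed, Theorem~\ref{thm:main} gives $k=O(\log z\sqrt{\log\log z})$.
Theorem~\ref{thm:main} answers the first question of
Problem~\ref{pro:main} up to a factor $\sqrt{\log k}$ in the exponent. We
do not remove this factor in general, so the second question stays open.
We do remove it for graphs excluding a fixed minor.

\smallskip

Our plan comes from the work of Esperet and Raymond~\cite{ER18} on shallow
minors. They first pass to an expander, whose tree-width is almost its
order. They then pass to a subcubic subgraph~\cite{CC15}, so that its
model in the host graph is small. We take the same two steps, but we
measure the model by its dimension instead of its number of vertices. We
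route in $G$ a sparse expander with $\Theta(k/\sqrt{\log k})$ edges, and
let an assignment change only along the routes. These may be long and may
overlap, but they span a vector space of small dimension. After a random
shift, no wide clause of the refutation can then be falsified. We choose
the routes at random, so that each remaining clause meets few of them.

Sampling paths from a concurrent flow to exploit large tree-width goes
back to Grohe and Marx~\cite{GM09,Mar10}. Random embeddings of one Tseitin
formula in another are used in~\cite{PRST16}.
Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}, and
Section~\ref{sec:pro} discusses what remains open.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Multigraphs have no loops. For a vertex set $A$, the \emph{cut}
$\delta(A)$ is the set of edges with exactly one end in $A$. Edge sets are
added as vectors over $\F_2$. An edge set \emph{joins} $u$ to $v$ if its
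vertices of odd degree are exactly $u$ and $v$, or if $u=v$ and it has no
such vertex. For a matrix $D$, we write
$D(I,J)=\sum_{i\in I,j\in J}D(i,j)$.

We use two classical results. The first is due to Reed (see
also~\cite{HW17}), and the second is Cheeger's inequality.

\begin{theorem}[\cite{Ree97}]\label{thm:reed}
A graph of tree-width at least $k$ has a set $T$ of $k$ vertices such that
any two subsets $I,J\subseteq T$ of equal size are connected by $|I|$
vertex-disjoint paths.
\end{theorem}

\begin{theorem}[\cite{SJ89}]\label{thm:cheeger}
Let $P$ be a symmetric stochastic matrix indexed by $W$. If
$P(A,W\setminus A)\ge\phi|A|$ whenever $|A|\le|W|/2$, then the second
largest eigenvalue of $P$ is at most $1-\phi^2/2$.
\end{theorem}

We also use standard concentration inequalities, for which we refer
to~\cite{BLM13}. In particular, a binomial variable of mean $\mu$ is at
most $\mu/2$ with probability at most $e^{-\mu/8}$, and is at least
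$t\ge6\mu$ with probability at most $2^{-t}$.

\subsection*{Terminals}
Let $T$ be a set of $k$ \emph{terminals}, each placed at a vertex of a
multigraph $H$. Several terminals may share a vertex. A path or an edge
set is said to join two terminals if it joins their vertices. Let
$\tau(A)$ be the number of terminals placed in $A$. We call $T$
\emph{linked} if
\[
  |\delta(A)|\ge\min\{\tau(A),\,k-\tau(A),\,k/3\}
  \qquad\text{for all }A\subseteq V(H).
\]
In this case, any two disjoint sets $I,J$ of $j\le k/3$ terminals are
connected by $j$ edge-disjoint paths, possibly trivial. This follows from
the max-flow min-cut theorem. Indeed, the number of terminals of $I$ in
$A$ minus the number of terminals of $J$ in $A$ is at most each of
$\tau(A)$, $k-\tau(A)$ and $j$.

\begin{lemma}\label{lem:reduce}
Let $G$ be connected, with maximum degree $\Delta$ and
$k=\tw(L(G))\ge3\Delta+6$. Then $G$ contains a subdivision of a
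$3$-edge-connected multigraph $H$ that has a linked set of $k$ terminals,
with at most $\Delta$ terminals at each vertex.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:reed} to $L(G)$, and place each of the resulting
$k$ edges of $G$, as a terminal, at one of its ends. A path of $L(G)$ from
a terminal in $A$ to a terminal outside $A$ contains an edge of
$\delta(A)$. So the terminals are linked in $G$.

Among the connected multigraphs with a subdivision in $G$ that have $k$
linked terminals, at most $\Delta$ per vertex, choose $H$ with fewest
vertices. Suppose that a minimum cut of $H$ has at most two edges. Both
its sides are connected, and as $k/3>2$, one side $A$ satisfies
$\tau(A)\le|\delta(A)|$. Move the terminals of $A$ to the outer ends of
the edges of $\delta(A)$, at most one along each edge, and delete $A$. If
there are two distinct outer ends, add an edge between them, which stands
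for a path through $A$. The new multigraph $H'$ is connected and has a
subdivision in $G$.

Let $B\subseteq V(H')$. If $B$ contains all or none of the outer ends,
then $B\cup A$ or $B$, respectively, has the same cut size and number of
terminals in $H$ as $B$ has in $H'$. Otherwise, we may assume by symmetry
that $B$ holds $j\le k/2$ terminals in $H'$. In $H$, the set $B\cup A$ has
the same cut size and holds $j$ or $j+1\le2k/3$ terminals, so this size is
at least $\min\{j,k/3\}$. Hence the terminals are linked in $H'$. A vertex
of $H'$ holds at most $\Delta+2\le k/3$ terminals. By linkedness it holds
no more than its degree, which is at most $\Delta$. This contradicts the
choice of $H$.
\end{proof}

\subsection*{Routing an expander}
Put $a=10^{-12}$. An \emph{expander flow of congestion $\gamma$} assigns
to each unordered pair of distinct terminals a weight $D(i,j)\ge0$ and a
random path $R_{ij}$ joining $i$ to $j$, such that
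\begin{enumerate}
\item[(F1)] $\sum_jD(i,j)\le1$ for each terminal $i$;
\item[(F2)] $\sum_{\{i,j\}}D(i,j)\Pr(e\in R_{ij})\le\gamma$ for each edge
$e$;
\item[(F3)] $D(I,T\setminus I)\ge ak$ for each \emph{balanced} set
$I\subseteq T$, meaning that $k/4\le|I|\le3k/4$.
\end{enumerate}
Such flows were introduced by Arora, Rao and Vazirani~\cite{ARV09}. The
next two lemmas are essentially theirs. We prove them because we need a
congestion that depends on the number of terminals and not on the number
of vertices. The variance argument in the first proof is the one
presented by Barak and Steurer~\cite{BS16}.

\begin{lemma}\label{lem:chaining}
Let $\theta=10^{-5}$. Let $F$ be a graph on $n\ge1000$ vertices in which
any two disjoint sets of at least $n/300$ vertices have an edge between
them. Assign to the vertices Euclidean vectors $v_i$ with
$\|v_i-v_j\|\le1$ for all $i,j$ and
$\sum_{i,j}\|v_i-v_j\|^2\ge n^2/4$. Then $\|v_i-v_j\|>\theta$ for some
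$i,j$ at distance at most $1+\sqrt{2\ln n}$ in $F$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector, and let
$g_i=\langle g,v_i\rangle$. Scan the edges of $F$ in a fixed order, and
greedily build a maximal matching $M$ among the edges $ij$ with
$|g_i-g_j|\ge1/5$. Orient each edge of $M$ towards the larger value. Let
$\xi_i$ be $1$ if $i$ is a head, $-1$ if $i$ is a tail, and $0$ otherwise.
Replacing $g$ by $-g$ reverses $M$, so $\E\xi_i=0$.

At least $1/8$ of the ordered pairs satisfy $\|v_i-v_j\|^2\ge1/8$, and
each of these has $|g_i-g_j|\ge1/5$ with probability at least $1/2$. So
the expected proportion of pairs with $|g_i-g_j|\ge1/5$ is at least
$1/16$. Suppose that $|M|\le n/300$. Some edge runs between the
$\lceil n/300\rceil$ lowest and the $\lceil n/300\rceil$ highest unmatched
vertices, and the values at its ends differ by less than $1/5$. Thus all
but $n/75+2\le n/64$ of the values lie in an interval of length less than
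$1/5$, and the proportion above is at most $1/32$. Therefore
$\Pr(|M|>n/300)\ge1/32$, and $\E|M|/5\ge2\theta n$.

Let $r=1+\lfloor\sqrt{2\ln n}\rfloor$, and suppose that
$\|v_i-v_j\|\le\theta$ whenever $i,j$ are at distance at most $r$. For
$0\le t\le r$, let $Y_i^t$ be the maximum of $g_j-g_i$ over all $j$ at
distance at most $t$ from $i$. Then $Y_i^t$ is a $\theta$-Lipschitz
function of $g$. By the Gaussian Poincar\'e inequality its variance is at
most $\theta^2$, so $\E(\xi_iY_i^t)\ge-\theta$. For $t<r$ we have
$Y_i^{t+1}\ge Y_j^t+1/5$ if $M$ has an edge from $i$ to $j$, and
$Y_i^{t+1}\ge Y_i^t$ in any case. Hence
\[
  \sum_iY_i^{t+1}\ge\sum_iY_i^t+\frac{|M|}5+\sum_i\xi_iY_i^t .
\]
Taking expectations gives $\sum_i\E Y_i^r\ge r\theta n$. But $Y_i^r$ is a
maximum of at most $n$ centered Gaussians of variance at most $\theta^2$,
so $\E Y_i^r\le\theta\sqrt{2\ln n}<r\theta$, a contradiction.
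\end{proof}

\begin{lemma}\label{lem:flow}
A linked set of $k\ge2000$ terminals has an expander flow of congestion
$O(\sqrt{\log k})$.
\end{lemma}

\begin{proof}
Let $r=1+\sqrt{2\ln k}$ and $\gamma=800r/\theta^2$. Consider the following
zero-sum game. The first player picks disjoint pairs of terminals, and a
path joining each pair. The second picks a balanced set $I$ and an edge
$e$. The first player receives
\[
  \frac1k\,\#\{\text{pairs separated by }I\}
  -\frac1\gamma\,\#\{\text{paths containing }e\}.
\]

Fix a mixed strategy of the second player. Let $\rho(e)$ be the
probability of the edge $e$, which we regard as its length. Let $v_i$ be
the vector with coordinate $\sqrt{\Pr(I)}$ for each $I\ni i$ and $0$
elsewhere, so that $\|v_i-v_j\|^2$ is the probability that $i$ and $j$ are
separated. We choose pairs greedily. While there are fewer than $k/20$
pairs, the set $T'$ of unused terminals has size at least $0.9k$. Each
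balanced set contains between $1/6$ and $5/6$ of $T'$, so the average of
$\|v_i-v_j\|^2$ over $T'\times T'$ is at least $5/18>1/4$.

Define a graph $F$ on $T'$ by making two terminals adjacent if a path of
length at most $400/k$ joins them. Two disjoint sets of at least
$|T'|/300$ terminals are connected by at least $3k/1000$ edge-disjoint
paths. These have total length at most $1$, so one of them gives an edge
of $F$. By Lemma~\ref{lem:chaining}, some pair in $T'$ is separated with
probability more than $\theta^2$ and is joined by a path of length at most
$400r/k$. We add this pair and this path. They contribute at least
$\theta^2/k-400r/(k\gamma)=\theta^2/(2k)$ to the expected payoff, which is
therefore at least $\theta^2/40\ge a$ in the end.

By the minimax theorem, the first player has a mixed strategy with
expected payoff at least $a$ against every choice of $I$ and $e$. Let
$D(i,j)$ be the probability that it picks the pair $\{i,j\}$, and let
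$R_{ij}$ be distributed as the path chosen in that event. Then (F1) and
(F3) hold. So does (F2), since the first part of the payoff is at most
$1$.
\end{proof}

We now extract an expander from the flow, and trade its number of vertices
for constant congestion. Let $\lambda=1-a^2/32$.

\begin{lemma}\label{lem:markov}
Suppose that $H$ is connected and that $T$ has an expander flow of
congestion $\gamma$, where $\gamma$ is a positive integer and
$k\ge4\gamma$. Then there are a set $W$ of $n\ge k/(2\gamma)$ terminals, a
symmetric stochastic matrix $P$ indexed by $W$, and random edge sets
$Q_{uv}$ joining $u$ to $v$, such that all eigenvalues of $P$ but one lie
in $[0,\lambda]$ and
\[
  \sum_{u,v\in W}P(u,v)\Pr(e\in Q_{uv})\le3
  \qquad\text{for each edge }e.
\]
\end{lemma}

\begin{proof}
Start with $T'=T$. As long as some $I\subseteq T'$ has $|I|\le|T'|/2$ and
$D(I,T'\setminus I)<a|I|$, delete $I$ from $T'$. If the set $Z$ of deleted
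terminals ever reaches size $k/4$, then at that moment $|Z|\le5k/8$ and
$D(Z,T\setminus Z)<a|Z|$, contrary to (F3). So the process ends with
$|T'|>3k/4$.

Take a closed walk that traverses each edge of a spanning tree of $H$
twice, and order $T'$ by the first visits of this walk. Cut the order into
$n=\lfloor|T'|/\gamma\rfloor\ge k/(2\gamma)$ consecutive groups, with
sizes in $[\gamma,2\gamma)$. Each group is spanned by a segment of the
walk, and each edge lies in at most two of these segments. Let $W$ consist
of the first terminal of each group, and let $T_u$ be the group of
$u\in W$.

For $u\ne v$ put $P(u,v)=D(T_u,T_v)/(4\gamma)$. By (F1), these entries sum
to at most $1/2$ in each row, and we fill the diagonal to make $P$
stochastic. The diagonal entries are then at least $1/2$, so the
eigenvalues are non-negative. If $A\subseteq W$ and $|A|\le n/2$, then the
groups of $A$ and those of $W\setminus A$ each contain at least
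$\gamma|A|$ terminals in total. By the choice of $T'$, we get
$P(A,W\setminus A)\ge a|A|/4$, and Theorem~\ref{thm:cheeger} gives the
bound $\lambda$.

Let $Q_{uu}=\emptyset$. For $u\ne v$ with $P(u,v)>0$, pick
$(i,j)\in T_u\times T_v$ with probability proportional to $D(i,j)$. Let
$Q_{uv}$ be the sum of $R_{ij}$ and the tree paths from $u$ to $i$ and
from $j$ to $v$. By (F2), the paths $R_{ij}$ contribute at most $1/2$ to
the displayed sum. The tree paths of a group stay in its segment, and
contribute at most $1$. Only two groups can contribute for a given edge.
\end{proof}

The next lemma is our sparsifier.

\begin{lemma}\label{lem:sparse}
There is an absolute constant $\eta>0$ with the following property.
Suppose that $H$ is connected and that $T$ has an expander flow of
congestion $\gamma$, where $\gamma$ is a positive integer and
$\eta k/\gamma\ge1$. Let $\cS$ be a family of at most $2^{\eta k/\gamma}$
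subsets of $E(H)$. Then there are an integer $N>\eta k/\gamma$, a
connected multigraph $X$ with at most $N$ edges whose vertices are at
least $\eta k/\gamma$ of the terminals, and for each edge $f=uv$ of $X$ a
set $Q_f\subseteq E(H)$ joining $u$ to $v$, such that with $d=N/1600$:
\begin{enumerate}
\item[(i)] every cut of $X$ with at most $4d$ edges has a side with fewer
than $|V(X)|/4$ vertices;
\item[(ii)] every $S\in\cS$ with $|S|\le6N$ meets $Q_f$ for at most $d$
edges $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:markov}. Fix a constant $p>0$ and a positive integer
$\ell$ with $\lambda^\ell\le p/40$ and $p\ell\le10^{-11}$. This is
possible because the first condition allows $\ell=O(\log(1/p))$. We choose
$\eta$ last, small enough in terms of $p$. In particular, $n$ is as large
as we need. Let $N=\lceil4000pn\rceil\le5000pn$.

A \emph{route} is obtained as follows. Start at a uniform element of $W$,
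make $\ell$ steps according to $P$, and add up independent samples of
$Q_{uv}$ for the steps $uv$ taken. The resulting set $Q$ joins the two
ends of the walk. These ends are $(u,v)$ with probability
$P^\ell(u,v)/n$. Since each step starts from the uniform distribution,
$\Pr(e\in Q)\le3\ell/n$ for each edge $e$.

\smallskip

We first choose the vertices. Let $U$ contain each element of $W$
independently with probability $p$, and let $m=|U|$. For $S\in\cS$ with
$|S|\le6N$, let $B_S(u,v)$ be $n$ times the probability that a route has
ends $(u,v)$ and meets $S$ if $u\ne v$, and let $B_S(u,u)=0$. The entries
of $B_S$ sum to at most $3\ell|S|\le18\ell N$, so
\[
  \E B_S(U,U)\le18p^2\ell N\le10^{-6}p^2n .
\]
The rows and columns of $B_S$ have sums at most $1$. So adding or removing
one element of $U$ changes $B_S(U,U)$ by at most $2$. By McDiarmid's
bounded differences inequality,
\begin{equation}\label{eq:bad}
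  B_S(U,U)\le2\cdot10^{-6}p^2n
\end{equation}
fails with probability at most $\exp(-10^{-12}p^4n/2)$. As
$|\cS|\le2^{2\eta n}$, we can fix $U$ so that \eqref{eq:bad} holds for all
these $S$ and $pn/2\le m\le2pn$.

The eigenvalue bound gives, for all $A,B\subseteq W$,
\[
  \bigl|P^\ell(A,B)-|A||B|/n\bigr|\le\lambda^\ell\sqrt{|A||B|}
  \le\frac m{20n}\sqrt{|A||B|}.
\]
Thus $P^\ell(A,B)\ge|A||B|/(2n)$ whenever $|A|,|B|\ge m/10$. Let $Z$ be
the sum of $P^\ell(u,v)$ over ordered pairs of distinct $u,v\in U$.
Applying the lower bound to two halves of $U$, and the upper bound to
$A=B=U$, we get $m^2/(5n)\le Z\le2m^2/n$.

\smallskip

We now choose the edges. Take $N$ independent routes, each conditioned on
having distinct ends in $U$. Their ends define a multigraph $X_0$ on $U$,
and we let $Q_f$ be the set associated with the edge $f$.

For disjoint sets $A,B\subseteq U$ of size at least $m/10$, each edge runs
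between $A$ and $B$ with probability $2P^\ell(A,B)/Z\ge1/200$. So the
probability that at most $N/400=4d$ edges do so is at most
$e^{-N/1600}\le e^{-2.5pn}$. There are at most $3^m\le e^{2.2pn}$ pairs
$A,B$. For $S$ as above, each $Q_f$ meets $S$ with probability
$B_S(U,U)/Z$, which is at most $10^{-4}$ by \eqref{eq:bad} and
$Z\ge p^2n/20$. So the probability that more than $d$ of them meet $S$ is
at most $2^{-d}$, and $d\ge2.5pn$. By a union bound, we can choose the
routes so that (ii) holds, and more than $4d$ edges run between any two
disjoint sets of at least $m/10$ vertices.

The multigraph $X_0$ then has a component $X$ with more than $0.9m$
vertices. Otherwise its components could be split into two classes, each
with at least $m/10$ vertices. A cut of $X$ with at most $4d$ edges has a
side with fewer than $m/10$ vertices, which gives (i). The lower bounds on
$N$ and $|V(X)|$ hold for small $\eta$.
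\end{proof}

\subsection*{Low-degree reasoning on the expander}
Our last lemma is the usual degree lower bound for Tseitin
formulas~\cite{BGIP01,Gri01}, in the form that we need. Let $X$ be a
connected multigraph satisfying (i) for some $d\ge0$, and fix
$u_0\in V(X)$. Consider functions of $y\in\F_2^{E(X)}$ with values in a
field of characteristic other than $2$. Each has a unique expansion
$q=\sum_Fq_F\chi_F$, where $F\subseteq E(X)$ and
$\chi_F(y)=(-1)^{\sum_{f\in F}y_f}$. The \emph{degree} of $q$ is the
largest $|F|$ with $q_F\ne0$. A function of at most $d$ variables has
degree at most $d$.

Call $A\subseteq V(X)$ \emph{small} if $|A|<|V(X)|/4$. Let $g_A$ be the
indicator function of the event that $\sum_{f\in\delta(A)}y_f$ differs
from $|A\cap\{u_0\}|$ in $\F_2$.

\begin{lemma}\label{lem:null}
There is a linear space of functions of degree at most $2d$, called
\emph{null}, with the following properties.
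\begin{enumerate}
\item[(a)] The constant $1$ is not null.
\item[(b)] If $q$ is null and both $q$ and $h$ have degree at most $d$,
then $qh$ is null.
\item[(c)] If $A$ is small and $|\delta(A)|\le d$, then $g_A$ is null and
has degree at most $d$.
\item[(d)] Over the reals, there is a linear functional $\Lambda$ on the
functions of degree at most $2d$ that vanishes on null functions, with
$\Lambda(1)=1$ and $\Lambda(q^2)\ge0$ whenever $q$ has degree at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $X$ is connected, every cut $F$ with $|F|\le4d$ is $\delta(A)$ for a
unique small set $A$. Put $\sigma(F)=-1$ if $u_0\in A$, and $\sigma(F)=1$
otherwise. The symmetric difference of two small sets is not the
complement of a small set. Hence
$\sigma(F\sd F')=\sigma(F)\sigma(F')$ whenever $F$, $F'$ and $F\sd F'$ are
cuts with at most $4d$ edges.

Call two sets of at most $2d$ edges equivalent if their symmetric
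difference is a cut. Choose a representative $F_\kappa$ in each class
$\kappa$, with $\emptyset$ representing its own class $\kappa_0$. Put
$\epsilon(F)=\sigma(F\sd F_\kappa)$ for $F\in\kappa$. Then
\begin{equation}\label{eq:sign}
  \epsilon(F)\epsilon(F')=\sigma(F\sd F')
  \qquad\text{for equivalent }F,F'.
\end{equation}
Let $q[\kappa]=\sum_{F\in\kappa}\epsilon(F)q_F$, and call $q$ null if
$q[\kappa]=0$ for all $\kappa$. Property (a) is clear, and (c) follows
from $g_A=\frac12\bigl(1-\sigma(\delta(A))\chi_{\delta(A)}\bigr)$.

For (b) we may assume that $h=\chi_J$ with $|J|\le d$. On sets of at most
$d$ edges, the map $F\mapsto F\sd J$ preserves equivalence and
non-equivalence. By \eqref{eq:sign}, it changes $\epsilon$ by the same
sign throughout each class. So every $(qh)[\kappa']$ is either an empty
sum or $\pm q[\kappa]$ for some $\kappa$.

For (d), put $\Lambda(q)=q[\kappa_0]$. If $|F|,|F'|\le d$, then
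$\Lambda(\chi_F\chi_{F'})$ is $\epsilon(F)\epsilon(F')$ when $F$ and $F'$
are equivalent, and $0$ otherwise. Thus
$\Lambda(q^2)=\sum_\kappa q[\kappa]^2$.
\end{proof}

\medskip

It remains to transfer a short refutation from $G$ to $X$.

\medskip

\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Let $\gamma=\lceil C\sqrt{\log k}\,\rceil$, where $C$ is the constant of
Lemma~\ref{lem:flow}. Suppose for a contradiction that
$\log s+\Delta<c'k/\gamma$, where $c'\le\eta/4$ is a sufficiently small
absolute constant. Since $\Delta\ge1$, we have $k/\gamma>1/c'$, and we may
assume that $k\ge\max\{2000,3\Delta+6\}$. Let $H$ and $T$ be given by
Lemma~\ref{lem:reduce}, and identify the vertices of $H$ with the
corresponding vertices of $G$. For $Q\subseteq E(H)$, let
$Q^*\subseteq E(G)$ be the union of the paths representing the edges of
$Q$. By Lemma~\ref{lem:flow}, the terminals have an expander flow of
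congestion $\gamma$.

List the terms that occur in the refutation. For resolution, these are its
clauses. For polynomial calculus, they are its monomials and the variables
by which a non-zero line is multiplied. For sums of squares, they are the
axioms $t_j$ and the monomials of the $q_i$ and $h_j$. The list has at
most $2s\le2^{\eta k/\gamma}$ entries. For a listed term $t$, let $S(t)$
be the set of edges of $H$ whose path in $G$ carries a variable of $t$.
Apply Lemma~\ref{lem:sparse} to the family of these sets, and fix
$u_0\in V(X)$.

\smallskip

As $G$ is connected, some $\alpha\in\F_2^{E(G)}$ satisfies every equation
of $\Ts(G,b)$ except the one at the vertex holding $u_0$. Let $Y$ be a
uniformly random element of the cycle space of $H$. For
$y\in\F_2^{E(X)}$, define the assignment
\[
  x(y)=\alpha+Y^*+\sum_{f\in E(X)}y_fQ_f^* .
\]
For a polynomial $q$, let $\hat q$ be the function $y\mapsto q(x(y))$.

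We claim that $Y$ can be chosen so that $\hat t=0$ for every listed term
$t$ with $|S(t)|>6N$. Put $S=S(t)$, and let $j$ be the number of
components of $H-S$. The projection of the cycle space of $H$ to the
coordinates in $S$ has the cycle space of $H-S$ as its kernel, so it has
dimension $|S|-(j-1)$. If $j\ge2$, then $3j\le2|S|$ by
$3$-edge-connectivity. So the dimension is always at least $|S|/3>2N$. For
a fixed $y$, the condition $t(x(y))=1$ prescribes $Y$ on all of $S$, and
so has probability at most $2^{-2N}$. There are at most $2^N$ choices of
$y$ and fewer than $2^N$ listed terms, which proves the claim.

Fix such a $Y$. If $|S(t)|\le6N$, then $\hat t$ depends only on those
$y_f$ for which $Q_f$ meets $S(t)$. By (ii), we conclude that $\hat t$
depends on at most $d$ variables for every listed term $t$.

\smallskip

Next we show that $\hat t$ is null for each listed axiom $t$. Let $t$
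belong to the equation at a vertex $v$ of $G$, and let $A$ be the set of
vertices of $X$ placed at $v$. This set is small, since
$|A|\le\Delta<\eta k/(4\gamma)$. As each $Q_f$ joins the ends of $f$, we
have
\[
  \sum_{e\ni v}x_e(y)=b(v)+|A\cap\{u_0\}|+\sum_{f\in\delta(A)}y_f .
\]
So $x(y)$ violates the equation at $v$ exactly when $g_A(y)=1$, and hence
$\hat t=\hat t\,g_A$. We may assume that $\hat t(y)=1$ for some $y$.
Changing any one $y_f$ with $f\in\delta(A)$ turns $g_A$, and thus
$\hat t$, into $0$. So $\hat t$ depends on all these variables, and
$|\delta(A)|\le d$. By (c) and (b), $\hat t$ is null.

\smallskip

We can now treat the three systems. In resolution, if $t$ is inferred from
$t_1$ and $t_2$, then $t=tt_1+tt_2$ on Boolean assignments. By (b) and
induction, $\hat t$ is null for every clause $t$. The empty clause is the
term $1$, which contradicts (a).

In polynomial calculus, $\hat q$ has degree at most $d$ for every line
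$q$. It is null if $q$ is an axiom, and zero if $q$ is $x_e^2-x_e$ or
$x_e+\bar x_e-1$. Linear combinations preserve nullity. So do the
multiplications, by (b), since their variables are listed. The last line
again contradicts (a).

For sums of squares, each $\hat h_j\hat t_j$ is null by (b). Applying
$\Lambda$ to the substituted identity gives
$-1=\sum_i\Lambda(\hat q_i^{\,2})\ge0$, which is absurd.

Hence $\log s+\Delta\ge c'k/\gamma$, and Theorem~\ref{thm:main} follows.
\hfill$\Box$

\section{Open problems}\label{sec:pro}

We do not know whether the factor $\sqrt{\log k}$ in
Theorem~\ref{thm:main} is needed. Removing it would answer the second
question of Problem~\ref{pro:main}. It would also turn
Corollary~\ref{cor:auto} into a polynomial simulation of resolution by
regular resolution on Tseitin formulas. One should not expect
Lemma~\ref{lem:flow} to hold with constant congestion in general, since
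the related semidefinite relaxation of balanced cuts has an unbounded
integrality gap~\cite{DKSV06}.

\medskip

For Frege systems of bounded depth, the known lower bound for all graphs
is also obtained through a wall~\cite{GIRS23}. Our substitution replaces
variables by sums modulo $2$, which may be long, so our proof does not
apply to these systems as it stands.

\begin{prob}
Fix a depth, and suppose that Tseitin formulas on the $k\times k$ grid
need Frege refutations of size $2^{k^{\beta-o(1)}}$ at this depth. Does
the same bound hold for all connected graphs of bounded degree and
tree-width $k$?
\end{prob}

Finally, the congestion of the flow is the only source of loss in our
proof. This gives the exact bound in proper minor-closed classes, for all
three proof systems and with no restriction on the degree.

\begin{observation}
For every $h$ there is $c_h>0$ such that, if the graph $G$ in
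Theorem~\ref{thm:main} has no $K_h$ minor, then
$\log s+\Delta\ge c_hk$.
\end{observation}

\begin{proof}
We may assume that $k\ge3\Delta+6$. The multigraph $H$ of
Lemma~\ref{lem:reduce} has no $K_h$ minor. Put $D(i,j)=1/k$ for all
distinct terminals $i,j$, so that (F1) and (F3) hold. The total weight
across a cut $\delta(A)$ is $\tau(A)(k-\tau(A))/k$, which is at most
$|\delta(A)|$ since the terminals are linked. By the theorem of Klein,
Plotkin and Rao~\cite{KPR93}, product demands that satisfy this cut
condition in a $K_h$-minor-free graph can be routed fractionally with
congestion bounded by a function of $h$. So there is an expander flow
whose congestion $\gamma$ depends only on $h$. With this $\gamma$, the
proof of Theorem~\ref{thm:main} gives $\log s+\Delta\ge c'k/\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR11} M.~Alekhnovich and A.~Razborov, Satisfiability,
branch-width and Tseitin tautologies, \emph{Comput. Complexity} 20 (2011).

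\bibitem{ARV09} S.~Arora, S.~Rao and U.~Vazirani, Expander flows,
geometric embeddings and graph partitioning, \emph{J. ACM} 56 (2009).

\bibitem{BS16} B.~Barak and D.~Steurer, \emph{Proofs, beliefs, and
algorithms through the lens of sum-of-squares}, lecture notes, 2016.

\bibitem{BW01} E.~Ben-Sasson and A.~Wigderson, Short proofs are
narrow---resolution made simple, \emph{J. ACM} 48 (2001).

\bibitem{BLM13} S.~Boucheron, G.~Lugosi and P.~Massart,
\emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BGIP01} S.~Buss, D.~Grigoriev, R.~Impagliazzo and T.~Pitassi,
Linear gaps between degrees for the polynomial calculus modulo distinct
primes, \emph{J. Comput. System Sci.} 62 (2001).

\bibitem{CC15} C.~Chekuri and J.~Chuzhoy, Degree-3 treewidth sparsifiers,
\emph{Proc. SODA}, 2015.

\bibitem{CT21} J.~Chuzhoy and Z.~Tan, Towards tight(er) bounds for the
excluded grid theorem, \emph{J. Combin. Theory Ser. B} 146 (2021).

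\bibitem{dCM23} A.~de Colnet and S.~Mengel, Characterizing
Tseitin-formulas with short regular resolution refutations,
\emph{J. Artificial Intelligence Res.} 76 (2023).

\bibitem{DR01} S.~Dantchev and S.~Riis, ``Planar'' tautologies hard for
resolution, \emph{Proc. FOCS}, 2001.

\bibitem{DKSV06} N.~Devanur, S.~Khot, R.~Saket and N.~Vishnoi, Integrality
gaps for sparsest cut and minimum linear arrangement problems,
\emph{Proc. STOC}, 2006.

\bibitem{ER18} L.~Esperet and J.-F.~Raymond, Polynomial expansion and
sublinear separators, \emph{European J. Combin.} 69 (2018).

\bibitem{GIRS23} N.~Galesi, D.~Itsykson, A.~Riazanov and A.~Sofronova,
Bounded-depth Frege complexity of Tseitin formulas for all graphs,
\emph{Ann. Pure Appl. Logic} 174 (2023).

\bibitem{Gri01} D.~Grigoriev, Linear lower bound on degrees of
Positivstellensatz calculus proofs for the parity, \emph{Theoret. Comput.
Sci.} 259 (2001).

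\bibitem{GM09} M.~Grohe and D.~Marx, On tree width, bramble size, and
expansion, \emph{J. Combin. Theory Ser. B} 99 (2009).

\bibitem{Haj26} M.~Hajiaghayi, A polynomial-time sixth-power excluded grid
theorem, arXiv:2611.16755, 2026.

\bibitem{HW17} D.~J.~Harvey and D.~R.~Wood, Parameters tied to treewidth,
\emph{J. Graph Theory} 84 (2017).

\bibitem{IRSS21} D.~Itsykson, A.~Riazanov, D.~Sagunov and P.~Smirnov,
Near-optimal lower bounds on regular resolution refutations of Tseitin
formulas for all constant-degree graphs, \emph{Comput. Complexity} 30
(2021).

\bibitem{IRS22} D.~Itsykson, A.~Riazanov and P.~Smirnov, Tight bounds for
Tseitin formulas, \emph{Proc. SAT}, 2022.

\bibitem{KPR93} P.~Klein, S.~Plotkin and S.~Rao, Excluded minors, network
decomposition, and multicommodity flow, \emph{Proc. STOC}, 1993.

\bibitem{Mar10} D.~Marx, Can you beat treewidth?, \emph{Theory Comput.} 6
(2010).

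\bibitem{PRST16} T.~Pitassi, B.~Rossman, R.~Servedio and L.-Y.~Tan,
Poly-logarithmic Frege depth lower bounds via an expander switching lemma,
\emph{Proc. STOC}, 2016.

\bibitem{Ree97} B.~Reed, Tree width and tangles: a new connectivity
measure and some applications, in \emph{Surveys in Combinatorics},
Cambridge University Press, 1997.

\bibitem{SJ89} A.~Sinclair and M.~Jerrum, Approximate counting, uniform
generation and rapidly mixing Markov chains, \emph{Inform. and Comput.} 82
(1989).

\bibitem{Tse68} G.~S.~Tseitin, On the complexity of derivation in
propositional calculus, in \emph{Studies in Constructive Mathematics and
Mathematical Logic, Part II}, 1968.

\bibitem{Urq87} A.~Urquhart, Hard examples for resolution, \emph{J. ACM}
34 (1987).

\end{thebibliography}

\end{document}
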